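\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}

\newcommand{\BC}{\mathbb C}
\newcommand{\BF}{\mathbb F}
\newcommand{\BL}{\mathbb L}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BR}{\mathbb R}
\newcommand{\BT}{\mathbb T}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\CA}{\mathcal A}
\newcommand{\CC}{\mathcal C}
\newcommand{\CE}{\mathcal E}
\newcommand{\CI}{\mathcal I}
\newcommand{\CK}{\mathcal K}
\newcommand{\CL}{\mathcal L}
\newcommand{\CO}{\mathcal O}
\newcommand{\CP}{\mathcal P}
\newcommand{\CR}{\mathcal R}
\newcommand{\Fa}{\mathfrak a}
\newcommand{\Fm}{\mathfrak m}
\newcommand{\DT}{\mathsf{DT}}
\newcommand{\dt}{\mathsf{dt}}
\newcommand{\sa}{\mathsf a}
\newcommand{\sm}{\mathsf m}
\newcommand{\sn}{\mathsf n}
\newcommand{\sq}{\mathsf s}
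\newcommand{\sD}{\mathsf D}
\newcommand{\sF}{\mathsf F}
\newcommand{\hA}{\widehat A}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\val}{val}

\begin{document}
\title[Donaldson--Thomas invariants of abelian threefolds]{Reduced Donaldson--Thomas invariants of abelian threefolds and quadratic orders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the reduced generalized Donaldson--Thomas invariants of abelian threefolds for every Chern character, with no restriction on rank, divisibility or discriminant. The answer is a multiple cover formula whose coefficients count zero-cycles on quadratic orders. In rank one it is the conjecture of Bryan--Oberdieck--Pandharipande--Yin. The proof compares different lifts to characteristic zero of an ordinary abelian threefold.
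\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\subsection{Reduced Donaldson--Thomas invariants}
Let $A$ be a complex abelian threefold. The group $G=A\times\hA$ acts on sheaves by translation and tensor product, and reduced Donaldson--Thomas (DT) invariants count its orbits \cite{Gu}. For ideal sheaves of curves they depend only on the Euler characteristic $n$ and the type $(d_1,d_2,d_3)$ of the curve class. Oberdieck and Shen \cite[Thm.~2]{OS1} proved
\begin{equation}\label{OS}
\DT_{n,(0,0,d)}=\frac{(-1)^{n-1}}{n}\sum_{k|(n,d)}k^2\qquad(n>0).
\end{equation}
Define coefficients $\sa(m)$ by
\[
\sum_{d,n}\sa(4d-n^2)y^nt^d=-(y-2+y^{-1})\prod_{m\ge1}\frac{(1-yt^m)^2(1-y^{-1}t^m)^2}{(1-t^m)^4}.
\]
By \cite[Sec.~5]{OS2} and the DT/PT correspondence of \cite{OS1},
\begin{equation}\label{base}
\DT_{n,(1,1,d)}=(-1)^n\sa(4d-n^2)\qquad(d\ge0).
\end{equation}
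Both formulas are special cases of a conjecture for all curve classes due to Bryan, Oberdieck, Pandharipande and Yin \cite{BOPY}.

Oberdieck, Piyaratne and Toda \cite{OPT} defined invariants for all Chern characters. Let $v\in H^{2*}(A,\BZ)$ be a non-zero Hodge class, and let $M_H(v)$ be the moduli space of $H$-Gieseker semistable sheaves of class $v$. The Hall algebra logarithm of Joyce and Song \cite{JS} gives a constructible function $\dt_v:M_H(v)\to\BQ$, which equals the Behrend function on the stable locus. Then
\[
\DT_H(v)=\int_{[M_H(v)^{\mathrm{fin}}/G]}\dt_v\,\mathrm de ,
\]
where $M_H(v)^{\mathrm{fin}}$ is the locus of finite stabilizers. The definition is extended to classes of the opposite sign by $\DT_H(-v)=\DT_H(v)$. An extension of the conjecture of \cite{BOPY} to primitive classes of higher rank is asked for in \cite{OPT}. We compute the invariants for all $v$. This includes the imprimitive classes, where strictly semistable sheaves contribute.

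\subsection{The multiple cover formula}\label{formula}
The following covariants of $v$ are recalled in Section~\ref{chern}:
\begin{itemize}
\item Igusa's quartic discriminant $\Delta=\Delta(v)\in\BZ$;
\item half of its gradient, a cubic expression $v^\flat\in H^{2*}(A,\BZ)$;
\item a quadratic expression $\theta_v\in\NS(G)$, and an integer $h(v)$ which measures its divisibility.
\end{itemize}
We call $v$ \emph{positive} if $\Delta\ge0$, $v^\flat\ne0$ and $\theta_v$ is semidefinite.

Assume $v^\flat\neq0$. In the algebra $\BQ[\sq]/(\sq^2+\Delta)$ consider
\[
O_k=\BZ\Big[\tfrac12\Big(-\frac{\Delta}{k^2}+\frac{\sq}{k}\Big)\Big],\qquad\text{and put}\qquad v^+=\tfrac12(v^\flat+\sq v).
\]
We call $k\ge1$ \emph{admissible} if $-\Delta/k^2$ is an integer congruent to $0$ or $1$ modulo $4$, and the coordinates of $v^+/k$ in a basis of $H^{2*}(A,\BZ)$ lie in the order $O_k$. These coordinates then generate an ideal $\Fa_k$ of finite index. Set
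\[
\sm(v,k)=\sum_zN(z)^2,
\]
where $z$ runs over the zero-cycles on $\Spec O_k$ with $0\le z\le[\Spec O_k/\Fa_k]$ whose norm $N(z)$ divides $\gcd(k,h(v))$. If $k$ is not admissible, set $\sm(v,k)=0$. Finally let
\[
\sn(v,k)=\sum_{a|(v,k)}a^5\,\sm\Big(\frac va,\frac ka\Big),\qquad
\sF(v)=\sum_{k\ge1}\frac1k\,\sn(v,k)\,\sa\Big(\frac{\Delta}{k^2}\Big).
\]
The sums are finite.

\begin{thm}\label{main}
Let $\Delta(v)\ge0$. For every polarization $H$,
\[
\DT_H(v)=\begin{cases}(-1)^{\Delta}\,\sF(v)&\text{if $v$ is positive},\\ 0&\text{otherwise.}\end{cases}
\]
\end{thm}

For example, let $\Theta$ be a principal polarization, $p$ a prime, and $v=p\,(1,0,-\Theta^2/2,-1)$. With $\chi=\big(\frac{-3}{p}\big)$ we obtain
\[
(-1)^p\,\DT_H(v)=\sa(3p^4)+\frac{1+p^2+p^5}{p}\,\sa(3p^2)+\frac{1+(1+\chi)p^2+p^4}{p^2}\,\sa(3).
\]

\subsection{Negative discriminant}
For $\Delta<0$ the invariants may depend on the stability condition. In \cite{OPT} an invariant $\DT_\sigma(v)$ is attached to every point $\sigma$ of the main component $\Stab^\circ(A)$ of the space of Bridgeland stability conditions, and each $\DT_H(v)$ is one of these. If $v$ is a sum of two semihomogeneous classes, we can write
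\begin{equation}\label{two}
v=r_1\ch(E_1)+r_2\ch(E_2),\qquad r_1,r_2\ge1,
\end{equation}
where the $E_i$ are shifts of simple semihomogeneous sheaves and $\Ext^*(E_1,E_2)$ is concentrated in degree $1$. Let $\phi_i$ be the phase of $E_i$ with respect to $\sigma$.

\begin{thm}\label{negative}
Let $\Delta(v)<0$. If $v$ is not a sum of two semihomogeneous classes, then $\DT_\sigma(v)=\sF(v)=0$. Otherwise $\DT_\sigma(v)=\varepsilon\,(-1)^\Delta\,\sF(v)$, where $\varepsilon$ is $1$, $\frac12$ or $0$ according as $\phi_2<\phi_1$, $\phi_2=\phi_1$ or $\phi_2>\phi_1$, and
\[
\sF(v)=-\frac1{\sqrt{-\Delta}}\sum_{a_1|r_1}\sum_{a_2|r_2}(a_1a_2)^2 .
\]
\end{thm}

\subsection{Curve counting}
Let $\sn(d_1,d_2,d_3,k)$ be the sum of the squares of the divisors of
\[
\gcd\Big(k,d_1,d_2,d_3,\frac{d_1d_2}k,\frac{d_1d_3}k,\frac{d_2d_3}k,\frac{d_1d_2d_3}{k^2}\Big)
\]
if all entries are integers, and zero otherwise. In rank one we obtain the full conjecture of \cite{BOPY}, in the form of \cite[Conj.~2]{OS1}.

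\begin{thm}\label{curves}
If $n>0$ or at least two of the $d_i$ are positive, then
\[
(-1)^n\,\DT_{n,(d_1,d_2,d_3)}=\sum_{k|n}\frac1k\,\sn(d_1,d_2,d_3,k)\,\sa\Big(\frac{4d_1d_2d_3-n^2}{k^2}\Big).
\]
\end{thm}

\subsection{Reduction modulo $p$}
An ordinary abelian threefold in characteristic $p$ has many lifts on which a given class $v$ stays algebraic, and the divisibility of $v$ varies from lift to lift. In our setting these lifts form a finite group. We show that every non-trivial Fourier coefficient of the DT invariant, viewed as a function on this group, localizes to the sheaves fixed by a subgroup $\mu_p$. Such sheaves come from an isogenous threefold. This gives a recursion which reduces all positive classes to \eqref{base}.

\subsection{Relation to other work}
(1) The other geometry studied in \cite{OS1} is $\mathrm{K3}\times E$. Its rank one theory has been solved in \cite{OS2,OPi,Ob}, and we do not consider it here. Multiple cover formulas for abelian surfaces are the subject of \cite{Bl,BC,OP}. The idea of comparing classes of different divisibility through a common degeneration appears in Blomme's tropical argument \cite{Bl}. The coefficients $\sa(m)$ were predicted in string theory \cite{MMS}, and Sen \cite{Sen} gave a divisor sum for a related index and a restricted set of charges.

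\noindent(2) Hotchkiss and Perry \cite{HP} combined deformations with the invariance theorem of \cite{OPT} to reduce certain higher rank invariants to curve counts. Our normal forms are a geometric version of those of Krutelevich \cite{Kr}. Theorem~\ref{negative} rests on the wall-crossing analysis of \cite{OPT}.

\noindent(3) We take the symmetrized obstruction theory on an affine bundle from Kuhn, Liu and Thimm \cite{KLT}. The use of cosections and matrix factorizations follows Kiem--Li \cite{KL} and Polishchuk--Vaintrob \cite{PV}. The shape of the localization formula resembles the mirror identity of Hausel and Thaddeus \cite{HT}.

\subsection{Plan of the paper}
Section~\ref{chern} collects the linear algebra. In Section~\ref{pairs} we express $\DT_H(v)$ by a virtual class, and in Section~\ref{normal} we bring $v$ into normal form. The localization formula is proven in Section~\ref{modp}. In Section~\ref{recursion} we solve the recursion and prove Theorems~\ref{main} and~\ref{curves}. Theorem~\ref{negative} is proven in Section~\ref{walls}.

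\subsection{Conventions}
Euler characteristics are orbifold Euler characteristics. We write $\nu_X$ for the Behrend function \cite{Be}, and $\Phi:D^b(A)\to D^b(\hA)$ for the Fourier--Mukai transform. The letters $i,j,k$, when used together as indices, form a permutation of $1,2,3$. The quantities $\DT$, $\sm$, $\sn$ and $\sF$ are zero on non-integral classes.

\section{Chern characters}\label{chern}
\subsection{Overview}
We define the covariants used in Section~\ref{formula}, compute them for diagonal classes, and recall the results of \cite{OPT} that we need.

\subsection{The datum of a class}
The lattice $\Lambda=H_1(G,\BZ)=H_1(A,\BZ)\oplus H^1(A,\BZ)$ acts on $H^*(A,\BZ)$ by contraction and cup product. The anticommutator $(x,y)=xy+yx$ is a unimodular form, and $H^{2*}(A,\BZ)$ is a half-spin representation of $\mathrm{Spin}(\Lambda)$. Let $\chi(a,b)=\int a^\vee b$, where $a^\vee=(-1)^{m(m-1)/2}a$ on $H^m$. Define $\theta_v$, an endomorphism $\mu_v$ of $\Lambda$, and $\Delta$, $v^\flat$ by
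\[
\theta_v(x,y)=\chi(xv,yv)=(\mu_vx,y),\qquad \mu_v^2=-\Delta(v),\qquad
\chi(w,v^\flat)=\tfrac12\tfrac{\mathrm d}{\mathrm dt}\Delta(v+tw)\big|_{t=0}.
\]
This $\Delta$ is the discriminant of \cite{OPT}. Modulo $2$ it is a quadratic form with polar form $\chi$. We have $\mu_v\equiv\Delta(v)$ modulo $2$, as both sides have the same polar form and vanish on monomials. Let $h(v)$ be the largest integer $h$ with $\mu_v\in\BZ+2h\End(\Lambda)$.

Assume $v^\flat\ne0$, and let $L(v)\subset\BQ[\sq]/(\sq^2+\Delta)$ be the lattice spanned by the coordinates of $v^+$. We call $(\Delta,h,L)$ the \emph{datum} of $v$, and put $g(v)=[O_1:L(v)]$. The coefficients of $\sq$ in $L(v)$ determine the divisibility of $v$, so $\sF(v)$ depends only on the datum.

A derived equivalence induces an isomorphism of the groups $G$ and a compatible isometry of integral cohomology \cite{GLO}. Hence the datum and positivity are preserved by derived equivalences, as they are by deformations. Positivity is also preserved by isogenies. The $p$-part of the datum is defined for classes in $H^{2*}(A,\BZ_p)$, and is invariant under $\mathrm{Spin}(\Lambda\otimes\BZ_p)$.

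\subsection{Diagonal classes}
Let $A=E_1\times E_2\times E_3$, let $\omega_i$ be the point class of $E_i$, and let
\begin{equation}\label{diag}
u=r(1,0,-\beta,-n),\qquad \beta=\sum_id_i\omega_j\omega_k,\qquad d=d_1d_2d_3 .
\end{equation}
A direct computation shows that, up to a global sign, $\theta_u$ is the sum of the forms $r^2\left(\begin{smallmatrix}2d_i&n\\ n&2d_jd_k\end{smallmatrix}\right)$ on the factors $E_i\times\widehat E_i$. Put $\tau,\bar\tau=\frac12(n\pm\sq/r^2)$, so that $\tau\bar\tau=d$. Then
\begin{equation}\label{uplus}
\begin{gathered}
\Delta=r^4(4d-n^2),\qquad h(u)=r^2\gcd(n,d_i,d_jd_k),\\
u^+=-r^3\Big(\bar\tau+\sum_id_jd_k\omega_i+\tau\beta+\tau^2\omega_1\omega_2\omega_3\Big).
\end{gathered}
\end{equation}
Here $n$ and the $d_i$ need not be integers. If $d\neq0$, then $u^+=-r^3\bar\tau\exp(\sum_i\tau\omega_i/d_i)$.

On any polarized $(A,H)$, a class of non-zero rank has the form $re^D(1,0,-\beta,-n)$ with $D,\beta,n$ rational. Over $\BR$ we can write $H=\sum\omega_i$ and $\beta$ as in \eqref{diag}. The $d_i$ are the eigenvalues of $\beta H\in\End(A)_\BQ$, so $\NS(A)_\BR$ contains $\sum f(d_i)\omega_i$ for every real polynomial $f$. By \eqref{uplus}, $v^\flat=0$ if and only if $n=0$ and $\beta$ has rank at most $1$. If $\Delta\ge0$ and $v^\flat\ne0$, then $\beta$ has rank at least $2$, and $v$ is positive if and only if all $d_i\ge0$.

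Let $r=1$ and let $n,d_i$ be integers. By \eqref{uplus}, $m$ is admissible if and only if $m|n$, $m|d_jd_k$ and $m^2|d$. In that case $O_m=\BZ[\bar\tau/m]$, and $O_m/\Fa_m$ is cyclic of order $\gcd(d/m^2,d_jd_k/m,nd_i/m,n^2/m)$. Therefore
\begin{equation}\label{rankone}
\sn(u,m)=\begin{cases}\sn(d_1,d_2,d_3,m)&\text{if }m|n,\\0&\text{otherwise.}\end{cases}
\end{equation}

\subsection{Derived equivalences}\label{known}
The stabilizer $\Xi(F)\subset G$ of a non-zero sheaf has dimension at most $3$, and $F$ is \emph{semihomogeneous} if equality holds. A semihomogeneous class is one of the form $\pm\ch(F)$ for such an $F$. By \cite{Mu}, a simple semihomogeneous sheaf has primitive Chern character and connected stabilizer. For two of them, $\Xi(E_1)\cap\Xi(E_2)$ is finite if and only if $\chi(E_1,E_2)\ne0$. It then has order $\chi(E_1,E_2)^2$, and $\Ext^*(E_1,E_2)$ lies in a single degree.

We use the following results of \cite{OPT}.
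\begin{enumerate}
\item[(O1)] The connected component $\Stab^\circ(A)$ is preserved by autoequivalences. It contains a stability condition with central charge $-\int e^{-B-\sqrt{-1}\,\omega}\ch$ for all $B,\omega\in\NS(A)_\BR$ with $\omega$ ample.
\item[(O2)] The only terms which contribute to the wall-crossing formula for $\DT_\sigma(v)$ come from decompositions $v=\gamma_1+\gamma_2$ into semihomogeneous classes with $\chi(\gamma_1,\gamma_2)\ne0$. There are none if $\Delta(v)\ge0$.
\item[(O3)] A simple semihomogeneous sheaf $E$ is stable for all $\sigma\in\Stab^\circ(A)$. The count of semistable objects of class $r\ch(E)$ modulo $G/\Xi(E)$ is $\sum_{a|r}a^{-2}$.
\end{enumerate}
An equivalence $D^b(A)\to D^b(A')$ whose kernel is a semihomogeneous vector bundle takes one of the stability conditions in (O1) to another, up to shift and scaling \cite[Thm.~1.1]{Pi}. Every equivalence is of this kind after composing with an autoequivalence, so it identifies the main components. Hence for $\Delta\ge0$ the invariant $\DT(v)=\DT_H(v)$ is independent of $H$ and is preserved by all derived equivalences.

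\section{Virtual classes of pairs}\label{pairs}
\subsection{Overview}
We rigidify semistable sheaves by a section, as in \cite{JS}. The obstruction theory and its cosections are constructed only on an affine bundle over the space of pairs. This suffices, since pullback along an affine bundle is an isomorphism on Chow groups and on $G_0$.

\subsection{Obstruction theories}\label{obs}
Let $\CA$ be a projective abelian scheme of relative dimension $3$ over a regular excellent ring $R$, and let $\CL$ be a vector bundle on $\CA$. A \emph{space of pairs} is a quasi-projective $R$-scheme $P$, open in the stack of pairs $(F,\CL\to F)$, at whose points $\Ext^{>0}(\CL,F)=0$ and $\End(F)\to V=\Hom(\CL,F)$ is injective.

The main example is the space of \emph{Joyce--Song pairs}. Here $\CL^{-1}$ is a large power of the polarization, $F$ is semistable, and the section lies in no proper subsheaf with the same reduced Hilbert polynomial. This space is projective over $R$. Indeed, let $Q^{ss}\to M$ be the GIT presentation of the projective moduli space of sheaves, which exists over $R$ by \cite{La}. One-parameter subgroups with a limit in $Q^{ss}$ correspond to filtrations by subsheaves with the same reduced Hilbert polynomial. So the Hilbert--Mumford criterion identifies $P$ with the GIT quotient of $Q^{ss}\times\mathbb P(V)$ relative to $M$.

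By Jouanolou's trick there is an affine bundle $\varpi:U\to P$ with $U$ affine. On $U$, represent $R\Hom(F,F)$ by a complex $C$ of vector bundles in degrees $0,\dots,3$. The deformation theory of pairs gives an obstruction theory with tangent complex $\BT_0=\mathrm{Cone}(C\to V)$. Represent Serre duality by a chain map $C\to C^\vee[-3]$, and represent $C\to V$ by its composite with a map $(C^3)^\vee\to V$. Using the transpose of the latter, put
\[
\BT=\big[\,C^0\to C^1\oplus V\to C^2\oplus V^\vee\to C^3\,\big]
\]
in degrees $-1,\dots,2$. The first map is injective and the last is surjective on fibers. The map $\BT^\vee\to\BT_0^\vee$ is bijective on $h^0$ and surjective on $h^{-1}$. So $\BT\oplus T_\varpi$ is the tangent complex of a perfect obstruction theory on $U$ over $R$. The class of $\BT$ is the pullback of
\[
T^{\mathrm{vir}}=-R\Hom(F,F)+V-V^\vee\in K^0(P).
\]
For every $\CO_U$-module $N$, Serre duality gives
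\begin{equation}\label{der}
h^{-1}(\BT^\vee\otimes N)=h^0(\BT_0\otimes N)=\Hom(\varpi^*\Omega_{P/R},N).
\end{equation}
Thus cosections are the same as vector fields. Over $\BC$ we may choose the duality map symmetric. Then $\BT\oplus T_\varpi\oplus\Omega_\varpi[-1]$ defines a symmetric obstruction theory on $U$.

\subsection{Determinants}\label{dets}
Let $J_1\subset\Pic(\CA/R)$ and $J_2\subset\Pic(\widehat\CA/R)$ be the components which contain $\det F$ and $\det\Phi F$, and let $\delta:P\to J=J_1\times_RJ_2$ be the resulting map. In our applications $J_i$ is smooth over the closed subscheme to which its class extends. Let $\CI_i\subset R$ be the ideal of this subscheme. The obstruction to extending the universal line bundle is a surjection
\[
o_i:H^2(\CO)^\vee\otimes\CO_{J_i}\to\CI_i/\CI_i^2\otimes\CO_{J_i}.
\]
By Serre duality, $H^2(\CO)^\vee$ is $\Lie\widehat\CA$ for $i=1$ and $\Lie\CA$ for $i=2$. The obstruction of a determinant is the trace of the obstruction \cite{LO}, and the two traces are dual to the infinitesimal action of $G$. So the composite
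\begin{equation}\label{semireg}
\Lie G\otimes\CO_U\to h^1(C)\to h^{-1}(\BT_0^\vee)\to h^{-1}(L_{U/R})
\end{equation}
is the map induced by $o_1$ and $o_2$. Every section of $h^1(C)$ lifts to a cosection \eqref{der}, and the lift is unique up to a section of $V$.

The map $\delta$ is equivariant for a homomorphism $G\to\hA\times A$. We call $v$ \emph{regular} if this is an isogeny, compare \cite{Gu}. On homology the homomorphism sends $x\in\Lambda$ to the components of $xv$ in $H^1\oplus H^5$. For $v=re^D(1,0,-\beta,-n)$, eliminating the first component shows that $v$ is regular if and only if
\begin{equation}\label{regular}
\det\big(n+\mathrm{tr}(\beta D)-\beta D\big)\ne0,
\end{equation}
where $\beta D$ acts on $\Lie A$.

\subsection{Comparison with DT invariants}
Let $R=\BC$. Let $v$ have positive rank, and assume that $\Delta(v)\ge0$ or that the rank is $1$. Let $P$ be the space of Joyce--Song pairs and $\chi=\operatorname{rk}V$. With $c_F$ the Fulton class, define
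\[
[P]^{\mathrm{red}}=\big\{c(T^{\mathrm{vir}})^{-1}\cap c_F(P)\big\}_6 .
\]

\begin{prop}\label{count}
Let $\delta:M_H(v)\to J$ be a morphism to a torsor under an abelian variety, equivariant for an isogeny from $G$ of degree $\gamma$. Then
\[
\delta_*[P]^{\mathrm{red}}=(-1)^{\chi-1}\chi\,\gamma\,\DT_H(v)\,[J].
\]
\end{prop}

\begin{proof}
Let $X$ have a perfect obstruction theory with tangent complex $T$. A surjection from a vector bundle $\CE$ onto the obstruction sheaf defines a cone $\mathfrak C\subset\CE$, and $c(\CE)\cap s(\mathfrak C)=c(T)^{-1}\cap c_F(X)$ by \cite{Si}. Apply this to the symmetric obstruction theory on $U$, with $\CE$ the cotangent bundle of a smooth ambient variety. By \cite[Sec.~4]{Be}, $\mathfrak C$ is the characteristic cycle of $\nu_U$. So the left side is the signed Chern--Schwartz--MacPherson class $\sum_m(-1)^mc_m^{SM}(\nu_U)$, see \cite{Ke}. Both sides arise from the corresponding classes on $P$ by applying $c(\Omega_\varpi)\cap\varpi^*$. Hence $[P]^{\mathrm{red}}=c^{SM}_6(\nu_P)$. By functoriality, the coefficient of $[J]$ is the $\nu_P$-weighted Euler characteristic of a general fiber of $P\to J$.

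Next we follow the proof of \cite[Thm.~5.27]{JS} relative to $M_H(v)$. Work in the Hall algebra of semistable sheaves with the reduced Hilbert polynomial of $v$, truncated above the rank of $v$. Write the class of all such sheaves as $\exp(\sum\epsilon_\alpha)$. By Joyce's no-poles theorem, $\eta_\alpha=(\BL-1)\epsilon_\alpha$ is a regular element. Every section generates a unique Joyce--Song pair. So the class of all Joyce--Song pairs is
\[
\exp\Big(\sum\BL^{\chi_\alpha}\epsilon_\alpha\Big)*\exp\Big(-\sum\epsilon_\alpha\Big)=e^{\partial}(1),\qquad
\partial x=\sum_\alpha\Big(\frac{\BL^{\chi_\alpha}-1}{\BL-1}\,\eta_\alpha*x+\{\eta_\alpha,x\}\Big),
\]
where $\chi_\alpha=\chi(\CL,\alpha)$. Integrate the Behrend function along the fibers over the coarse moduli spaces. By the Behrend function identities \cite[Thm.~2.6]{To} this is a Poisson homomorphism, with product given by direct sum \cite[Sec.~2]{OPT}. By definition it sends $\eta_\alpha$ to $-\dt_\alpha$. Thus the pushforward of $\nu_P$ to $M_H(v)$ is $(-1)^{\chi-1}\chi\,\dt_v$, plus a linear combination of pushforwards of functions $\dt_{v_1}\boxtimes\dots\boxtimes\dt_{v_l}$ with $l\ge2$ and $\sum v_i=v$. The first term gives the stated formula.

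The other terms are absent in rank $1$, so assume $\Delta\geq0$. A fiber of $\prod M_H(v_i)\to J$ is preserved by the abelian variety $\ker(G^l\to J)^\circ$, which has dimension $6(l-1)$. Its weighted Euler characteristic vanishes unless this group has a fixed point. Stabilizers in $G$ have dimension at most $3$, so a fixed point forces $l=2$ and both sheaves to be semihomogeneous. Their stabilizers meet in a finite group, because $G\to J$ is an isogeny. Hence $\chi(v_1,v_2)\neq0$, which contradicts (O2).
\end{proof}

\begin{prop}\label{deform}
Let $v$ have non-zero rank, $\Delta\ge0$ and $v^\flat\ne0$. Then $\DT(v)$ is constant in polarized families in which $v$ remains a Hodge class.
\end{prop}

\begin{proof}
We may assume that the rank is positive and the base is a smooth affine curve. The classes $D$ and $H\beta H$ are Hodge on the whole family. Since $\beta$ has rank at least $2$, condition \eqref{regular} holds after adding a large multiple of $H\beta H$ to $D$. So, after a finite base change and a twist by a line bundle, $v$ is regular.

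Now $\CI_1=\CI_2=0$, and \eqref{semireg} gives six cosections on $U$ which map to zero in $h^{-1}(L_{U/R})$. They are independent at every point, since all stabilizers are finite. Removing them from $\BT\oplus T_\varpi$ gives a relative perfect obstruction theory. Its virtual class descends to $P$, and by \cite{Si} it restricts to $[P_t]^{\mathrm{red}}$ on every fiber. Proposition~\ref{count} gives the claim.
\end{proof}

\section{Normal forms}\label{normal}
\subsection{Overview}
In this section $\Delta\ge0$. Two classes are \emph{equivalent} if they are connected by derived equivalences and by deformations as in Proposition~\ref{deform}. Equivalent classes have the same invariant and the same datum. A \emph{normal form} is a class \eqref{diag} with integer entries such that
\[
r,d_1,d_2\ge1,\qquad d_3\ge0,\qquad d_1\,|\,d_2\,|\,\gcd(d_3,n).
\]
For a normal form, \eqref{uplus} gives
\begin{equation}\label{nfdatum}
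h(u)=r^2d_1,\qquad L(u)=r^3\langle\bar\tau,d_1d_2\rangle,\qquad g(u)=r^4d_1d_2 .
\end{equation}

\begin{prop}\label{nf}
Every positive class is equivalent to a normal form, and positive classes with the same datum are equivalent. If $v$ is not positive, then $\DT(v)=0$.
\end{prop}

\subsection{Abelian subvarieties}
\begin{lemma}\label{sub}
Let $v$ have positive rank and $c_1=H$ ample, and let $N\ge1$. Prescribe modulo $N$ a primitive decomposable class in $H_2(A,\BZ)$, respectively in $H^2(A,\BZ)$. After a deformation of $(A,v)$ there is an elliptic curve, respectively an abelian surface, in $A$ whose class is a unit multiple of the prescribed one modulo $N$.
\end{lemma}

\begin{proof}
The endomorphism $\beta H$ is Rosati symmetric, so it generates a product of totally real fields. The $H$-positive complex structures which commute with it form a product of Siegel spaces, on which $v$ stays Hodge. Decompose $H_1(A,\BQ)$ into hyperbolic planes over these fields. This embeds $\BQ[\beta H]$ in a totally real \'etale cubic algebra $F$ such that $H_1(A,\BQ)\cong F^2$ and $H$ is the trace of an $F$-bilinear alternating form $H_F$.

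The pairs $(x,y)$ with $H_F(x,y)$ totally positive form a non-empty open cone, which meets every congruence class. For such a pair, the $F$-linear complex structure $x\mapsto y\mapsto-x$ is $H$-positive, and $x,y$ span an elliptic curve. The class $Hx\wedge Hy$ is proportional to that of the complementary surface. For the second claim, impose the congruences on $(Hx,Hy)$.
\end{proof}

\subsection{Proof of Proposition \ref{nf}}
We may assume that $v$ has positive rank. Suppose $v^\flat=0$, so that $v=re^D(1,0,-\beta,0)$ with $\beta$ of rank at most $1$. Let $A_0\subset A$ be the elliptic curve which carries $\beta$, or $A_0=A$ if $\beta=0$. The vectors $x-\iota_xD$ with $x\in H_1(A_0,\BQ)$ annihilate $v$ and define an abelian subvariety of $G$. By Grothendieck--Riemann--Roch, the ample determinant line bundle of $M_H(v)$ is numerically trivial on its orbits. So no stabilizer is finite and $\DT(v)=0$.

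Now let $v^\flat\ne0$, and write $v=rv_0$ with $v_0=(a_0,a_1,a_2,a_3)$ primitive. After a twist, $a_1$ is ample and $a_3\ne0$. By Lemma~\ref{sub} we can find the class $S$ of an abelian surface such that, modulo every prime dividing $a_3$,
\[
S\not\equiv0,\qquad Sa_1\not\equiv0\ \text{ if }a_1\not\equiv0,\qquad Sa_2\not\equiv0\ \text{ if }a_2\not\equiv0 .
\]
Twist by $S$. The result is $(a_0,\,a_1+a_0S,\,a_2+Sa_1,\,a_3+Sa_2)$. Its last entry is non-zero, after replacing $S$ by $(1+|a_3|)S$ if necessary. Let $p$ divide the last two entries. Since $S^2=0$, it divides $Sa_2$, hence $a_3$, hence $a_2$, hence $a_1$. So it does not divide $a_1+a_0S$. Repeating the step once, we reach $\gcd(a_2,a_3)=1$.

Apply $\Phi$, a shift and a twist. Now $a_0>0$, the class $a_1$ is ample, and $\gcd(a_0,a_1)=1$. By Lemma~\ref{sub} we may assume that $A$ contains an elliptic curve $E$ with $\gcd(a_0,a_1\cdot E)=1$. Choose $x>0$ and $y$ with $x\,(a_1\cdot E)+ya_0=1$. The moduli space of stable sheaves of rank $x$ and degree $y$ on the fibers of $A\to A/E$ is fine, and is an abelian threefold derived equivalent to $A$ \cite{BM}. The transform of $v_0$ has rank $1$. After a twist we obtain $v=r(1,0,-\beta,-n)$ with $\beta,n$ integral.

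If $v$ is not positive, then $\beta$ has a negative eigenvalue, so $\beta\cdot H<0$ for some polarization $H$. By Bogomolov's inequality $\DT(v)=0$.

If $v$ is positive, we deform it to a diagonal class with $d_1|d_2|d_3$. When $\beta$ has rank $3$, this is the connectedness of the moduli space of polarized abelian threefolds of a given type. When $\beta$ has rank $2$, it lies on an abelian surface $S$. For any polarization, the cone in the proof of Lemma~\ref{sub} contains a lift of a basis of $H_1(A,\BZ)/H_1(S,\BZ)$. So we can deform $A$ to $S\times E$, and then deform $S$.

For $c\in\BZ$, apply the autoequivalence of $E_3$ with $1\mapsto1$ and $\omega_3\mapsto\omega_3+c$, and twist by $c(d_2\omega_1+d_1\omega_2)$. This fixes $r,d_1,d_2$ and acts by
\begin{equation}\label{shift}
(d_3,n)\mapsto(d_3+cn+c^2d_1d_2,\ n+2cd_1d_2).
\end{equation}
If $d_2\nmid n$, the move with $c=1$ lowers $\gcd(d_jd_k)$. So a representative with $d_1|d_2|d_3$ and $d_1d_2$ minimal is a normal form. Finally, by \eqref{nfdatum} the datum of a normal form determines $r,d_1,d_2,\Delta$ and $n$ modulo $2d_1d_2$. Hence it determines the normal form up to \eqref{shift}.
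\qed

\section{Reduction modulo $p$}\label{modp}
\subsection{Overview}
Fix a prime $p$. Let $E$ be an elliptic curve with complex multiplication by a maximal order in which $p$ splits. It is the canonical lift of an ordinary curve over $\Bbbk=\overline\BF_p$. Let $A=E^3$ and write
\[
H_1(A,\BZ_p)=T\oplus T',\qquad T=\langle t_1,t_2,t_3\rangle,\quad T'=\langle t_1',t_2',t_3'\rangle
\]
for the eigenspace decomposition, with $T$ the Tate module of the formal group and $\omega_i=t_i^*\wedge t_i'^*$. Put $\vartheta_i=t_j'^*\wedge t_k'^*$, and let $Y\subset H^{2*}(A,\BZ_p)$ be the lattice of classes
\[
y=\sum_{l=1}^3(y_l'+y_l''\omega_l)\vartheta_l,\qquad y_l',y_l''\in\BZ_p .
\]

Let $u$ be a class \eqref{diag} with integer entries, $r,d_1,d_2\ge1$ and $d_3\ge0$. Assume $\Delta\ge0$ or $r=1$. Fix an index $i$, and let $K\subset A$ be generated by $t_i/p$. For a class $w$, let $w'$ be the rational class on $A/K$ which pulls back to $w$. In coordinates, the terms containing $\omega_i$ are divided by $p$. We assume that $u'$ is integral. Put $\sD(v)=(-1)^{\Delta(v)}\DT(v)$ and $\psi(x)=\exp(2\pi\sqrt{-1}\,x/p)$.

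\begin{thm}\label{local}
There are a divisor class $D$ and, for each $y\in Y$, an abelian threefold $A_y$ with a subgroup $K$ of order $p$ and an integral Hodge class $v_y$, such that:
\begin{enumerate}
\item[(a)] $(A_y,v_y)$ is related to $(A,e^Du)$ by a quasi-isogeny which is an isomorphism away from $p$. In a suitable basis of $H_1(A_y,\BZ_p)$ we have $v_y=e^D(u+y)$ and $K=\langle t_i/p\rangle$. The $p$-parts of the data of $v_y$ and $v_y'$ are those of $u+y$ and $(u+y)'$.
\item[(b)] For every $a\ge1$,
\[
\int_{p^{a-1}Y}\psi\big(p^{1-a}y_i''\big)\Big(\sD(v_y)-\frac1p\,\sD(v_y')\Big)\,\mathrm dy=0 .
\]
\end{enumerate}
\end{thm}

\subsection{Serre--Tate lifts}\label{ST}
We recall the following from \cite{Ka}. The deformation space of $A_\Bbbk$ is the formal torus with cocharacter lattice $\Hom(T',T)$. Let $Q\in\Hom(T',T)$ act on cohomology as a derivation. The locus to which a divisor class $c$ on $A_\Bbbk$ or $\hA_\Bbbk$ extends is the kernel of the homomorphism of formal tori defined by $Q\mapsto Q\cdot c$. A torsion point is represented by some $Q\in\Hom(T',T)\otimes\BQ_p$. The corresponding lift is quasi-isogenous to $A$, with Tate module $(1+Q)(T\oplus T')$.

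\begin{lemma}\label{generic}
There are an ample class $H$ and a divisor class $D\equiv0\bmod p$ such that $v=e^Du$ is regular and $Q\mapsto(Q\cdot H,Q\cdot v)$ is injective.
\end{lemma}

\begin{proof}
Both conditions are Zariski open, and $\NS(A)\otimes\BQ_p$ is the space of all $3\times3$ matrices. Condition \eqref{regular} is non-empty because $\beta$ has rank at least $2$. The equations $Q\cdot H=Q\cdot D=Q\cdot\beta=0$ say that $S=HQ$, $X_1S$ and $X_2S$ are symmetric, where $X_1=DH^{-1}$ and $X_2=H\beta$. Up to conjugation, every pair $(X_1,X_2)$ with $\operatorname{rk}X_2=\operatorname{rk}\beta$ occurs. Take $X_1$ diagonal with distinct entries, so that $S$ is diagonal. Take for $X_2$ a cyclic permutation matrix, and subtract the identity if $\beta$ has rank $2$. Then $S=0$.
\end{proof}

Let $W$ be a sufficiently large finite extension of the Witt ring of $\Bbbk$, embedded in $\BC$. Let $\operatorname{Spf}R$ be the formal subtorus over $W$ with cocharacter lattice $X=\{Q:Q\cdot H=0\}$. It has relative dimension $6$. Since $H$ extends, we obtain a projective abelian scheme $\CA$ over $R$. The group $K$ extends to a subgroup $K\cong\mu_p$ of $\CA$. Let $\pi:\CA\to\CA'=\CA/K$ be the quotient.

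By Lemma~\ref{generic}, the map $Q\mapsto-e^{-D}(Q\cdot v)$ embeds $X$ in $Y$ with finite index. So the locus $B_v\subset\Spec R$ to which both determinants extend is a finite flat group scheme over $W$, with points $Y/X$. Let $A_y$ be the complex fiber over the point $y$, and let $v_y$ be the class $v$ on $A_y$. In the basis transported by $1+Q$ we have $v_y=v-Q\cdot v=e^D(u+y)$. As $D$ is integral on $A/K$, this proves Theorem~\ref{local}(a).

Each $\lambda\in Y^\vee$ defines a character $q^\lambda\in R^\times$, and the functions $q^\lambda-1$ generate the ideal $\CI=\CI_1+\CI_2$ of $B_v$. Let $\Fm$ be the maximal ideal of $R$. The maps $o_1,o_2$ give a surjection $o:\Lie G_\Bbbk\to\CI/\Fm\CI$. It is an isomorphism, since $\CI$ has height $6$.

\begin{lemma}\label{direction}
If $\lambda\equiv y_i''\bmod p$, then $q^\lambda-1$ represents $o(\xi)$ for a generator $\xi$ of $\Lie K_\Bbbk$.
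\end{lemma}

\begin{proof}
The class of $q^\lambda-1$ in $\CI/\Fm\CI$ is non-zero and depends only on $\lambda$ modulo $p$. As $e^D\equiv1$ on $Y$, we may assume that $\lambda(y)$ is the coefficient of $\omega_i\vartheta_i$ in $e^Dy$. Then $q^\lambda-1\in\CI_2$. On $\CA'$ this coefficient is divided by $p$, so $q^{\lambda/p}-1$ lies in the corresponding ideal $\CI_2'$. Hence $q^\lambda-1\in\Fm\CI_2'$.

The dual isogeny $\hat\pi$ is \'etale and $\Phi\circ\pi^*=\hat\pi_*\circ\Phi$. So the class which defines $\CI_2$ is the norm of the class which defines $\CI_2'$, and its obstruction is the trace of the other one. Under the isomorphisms $o_2$ and $o_2'$, the map $\CI_2/\Fm\CI_2\to\CI_2'/\Fm\CI_2'$ therefore becomes $\hat\pi^*$ on $H^1(\CO)$, up to a non-zero scalar. This is $\mathrm d\pi$, whose kernel is $\Lie K_\Bbbk$.
\end{proof}

\subsection{Charts}\label{charts}
Let $P$ be a $K$-invariant space of pairs on $\CA$, with $\CL$ pulled back from $\CA'$, and let $f\in\CI$ represent $o(\xi)$. The construction below also applies over $R=\Bbbk$, with $f=0$ and any Chern character.

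Choose $U$ as the pullback of an affine bundle over $P/K$, so that $U^K=\varpi^{-1}(P^K)$. An action of $K$ on an affine scheme is a $\BZ/p$-grading, and all choices in Section~\ref{obs} can be made homogeneous. Embed $U$ equivariantly in an affine space over $R$. Let $Z$ be the spectrum of the completion of this space along the closed fiber $U_\Bbbk$, and let $I$ be the ideal of $U$ in $Z$. Since $U$ is affine, the obstruction theory is represented by a surjection from an equivariant vector bundle onto $I/I^2$. Lift it to an equivariant bundle $\CE$ on $Z$ and a surjection $s:\CE\to I$.

By \eqref{semireg} and the surjectivity of the $o_i$, there is a cosection which maps to $f\in I/I^2$ and whose image in $h^1(C)$ is, on $U_\Bbbk$, the infinitesimal translation by $\xi$. After adding a section of $V$, its restriction to $U_\Bbbk$ corresponds under \eqref{der} to the vector field $\xi$ of the $K$-action on $P$. Take its invariant part, and lift it to an invariant section $\sigma$ of $\CE$. Then $s(\sigma)-f\in I^2=s(I\CE)$. After a correction by an element of $I\CE$ we have
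\[
s(\sigma)=f .
\]

On $Z^K$, write $\CE=\CE^{\mathrm f}\oplus\CE^{\mathrm m}$ for the fixed and moving parts, and let $N$ be the normal bundle. All closed points of $Z$ lie in $U_\Bbbk$.

\begin{lemma}\label{isotropic}
The section $\sigma$ vanishes at a closed point $x$ if and only if $x$ is fixed. At such a point the derivative of $(s,\sigma)$ embeds $N_x$ as a maximal isotropic subspace of $(\CE_x^{\mathrm m})^\vee\oplus\CE^{\mathrm m}_x$.
\end{lemma}

\begin{proof}
By \eqref{der}, the zero scheme of $(s,\sigma)$ on $Z_\Bbbk$ is the zero scheme of $\xi$, which is $U^K_\Bbbk$. This gives the first claim and the injectivity. Restrict $s(\sigma)=f$ to the slice through $x$ in $Z_\Bbbk$ spanned by the moving coordinates. There $f=0$, and the fixed components of $s$ and $\sigma$ vanish to second order. The quadratic term gives isotropy.

The sheaf at $x$ is a pullback $\pi^*F'$. Write $\pi_*\CO=\bigoplus_{w\in\BZ/p}\CP^w$. The weight spaces of $\Ext^*(F,F)$ are the groups $\Ext^*(F',F'\otimes\CP^w)$, which have Euler characteristic zero. So the moving part of $T^{\mathrm{vir}}$ has rank zero, and $\dim N_x=\dim\CE_x^{\mathrm m}$.
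\end{proof}

Clifford multiplication makes $\bigwedge\CE^{\mathrm m}_x$ a free module of rank one over $\bigwedge N_x$. Let $\ell_x$ be the line annihilated by $N_x$. This pure spinor is even or odd according to the parity of
\[
\dim(N_x\cap\CE_x^{\mathrm m})=\dim(T_xP_\Bbbk)^{\mathrm m}.
\]
The lines $\ell_x$ form a subbundle $\ell$ over the reduced scheme of $U^K_\Bbbk$. In particular the parity is locally constant.

\subsection{The sign}
For a sheaf $F'$ on $\CA'_\Bbbk$ put
\[
\kappa(F')=\sum_{w\ne0}\big(\dim\Ext^1(F',F'\otimes\CP^w)-\dim\Hom(F',F'\otimes\CP^w)\big)\in\BZ/2 .
\]
Then $\dim(T_xP_\Bbbk)^{\mathrm m}\equiv\dim V^{\mathrm m}+\kappa(F')$. We identify Chern characters on $\CA'_\Bbbk$ with classes on its canonical lift.

\begin{lemma}\label{sign}
We have $\kappa(F')\equiv(p-1)\Delta(\ch F')$.
\end{lemma}

\begin{proof}
By Serre duality the terms $w$ and $-w$ agree. This settles odd $p$.

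Let $p=2$. Locally on the base, a flat family of sheaves $F'$ is a family of quotients of a sufficiently negative bundle. So it maps to the fixed locus of a space of pairs over $\Bbbk$. By Section~\ref{charts}, $\kappa$ is locally constant in the family. In particular it has the same value on an extension and on the direct sum. Serre duality gives $\kappa(F_1\oplus F_2)=\kappa(F_1)+\kappa(F_2)+\chi(F_1,F_2)$, and $\Delta$ obeys the same rule. Hence $\kappa+\Delta$ is a homomorphism from the Grothendieck group to $\BZ/2$.

Under $\Phi$, tensoring by $\CP$ becomes translation by a non-zero point $t$ of the dual variety. The Grothendieck group of the dual is generated by very positive vector bundles. If such a bundle has rank $m$, then $m-1$ general sections degenerate in dimension at most $1$. By a dimension count they never degenerate at both $x$ and $x+t$. So the group is generated by ample line bundles, and by high twists of sheaves of dimension at most $1$ whose support is disjoint from its translate. Up to shift, these generators are transforms of vector bundles, and they have $\Delta=0$. For the second kind, all the Ext groups in $\kappa$ vanish. For the first kind, $\kappa=h^1(\alpha)-h^0(\alpha)$ for some $\alpha\in\Pic^0$, which is even.
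\end{proof}

\subsection{Proof of Theorem \ref{local}(b)}
Let $P$ be the space of Joyce--Song pairs of class $v$ on $\CA$. It is projective over $B_v$. Let $\gamma$ be the degree of the isogeny attached to $v$, and write $\chi=\operatorname{rk}V=p\chi'$. The fixed locus of the complex fiber $P_y$ is the space $P_y'$ of Joyce--Song pairs of class $v_y'$ on $A_y/K$. The fixed part of $T^{\mathrm{vir}}$ is the class $T^{\mathrm{vir}}$ of $P_y'$. The isogeny attached to $\delta|_{P'_y}$ also has degree $\gamma$, because $A_y\times\widehat{A_y/K}$ covers both groups $G$ with degree $p$.

Choose $b\ge\operatorname{rk}\CE$ with $b\equiv(p-1)(\chi'+\Delta(v'))$ modulo $2$. By Lemma~\ref{sign}, $\ell$ has the parity of $b$. Let $\Psi(y)$ be the coefficient of $[J]$ in $\delta_*\big([P_y]^{\mathrm{red}}-(-1)^b[P_y']^{\mathrm{red}}\big)$. By Proposition~\ref{count},
\[
\Psi(y)=(-1)^{\chi-1+\Delta}\chi\gamma\Big(\sD(v_y)-\frac1p\,\sD(v_y')\Big).
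\]
It suffices to show, for every $\lambda\in Y^\vee$ with $\lambda\equiv y_i''\bmod p$, that
\begin{equation}\label{fourier}
\int_Y\exp\big(2\pi\sqrt{-1}\,\lambda(y)/p^a\big)\Psi(y)\,\mathrm dy=0 .
\end{equation}
Indeed, (b) is the average of \eqref{fourier} over these $\lambda$. As $\Psi$ is $X$-invariant, \eqref{fourier} is trivial unless $\lambda(X)\subset p^a\BZ_p$. In that case put
\[
z=q^{\lambda/p^a}\in R,\qquad f=z^{p^a}-1,\qquad S=W[[z-1]],\qquad\bar S=S/f .
\]
Since $z-1$ is non-zero modulo the maximal ideal of $W$, the ring $R$ is flat over $S$. By Lemma~\ref{direction} we have a chart $(Z,\CE,s,\sigma)$ for $f$.

\vspace{3pt}\noindent\textbf{Step 1: A map of Koszul complexes.}
Since $Z^K$ is affine and complete, $\ell$ extends to a line bundle on $Z^K$. There are also maps $\rho_j:\bigwedge^j\CE^{\mathrm m}\to\ell$, for $j\equiv b\bmod2$, whose sum is the identity on every $\ell_x$. Consider the Koszul complexes
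\[
\CK=\textstyle\bigwedge\CE\ \text{ on }Z,\qquad\CK'=\bigwedge\CE^{\mathrm f}\otimes\ell\ \text{ on }Z^K,
\]
with differential $\iota_s$. Their terms are flat over $S$, and $\sigma\wedge$ is a square-zero null-homotopy for $f$. Restriction to $Z^K$ followed by $\rho_j$ is a map $\CK\to\CK'$ of degree $j$ which commutes with $\iota_s$ and $\sigma\wedge$.

Let $\eta$ be a variable of degree $2$, and form
\[
\widetilde\CK=\bigoplus_{m\ge0}(\CK\otimes_S\bar S)\,\eta^{-m}\quad\text{with differential}\quad\iota_s+\eta\,\sigma\wedge ,
\]
where $\eta$ kills the summand $m=0$. This is the Eisenbud--Shamash complex, and it is quasi-isomorphic to $\CK$ \cite[Sec.~2]{AB}. Define $\widetilde\CK'$ in the same way. Let $\CC$ be the cone of
\[
\sum_j\eta^{(b-j)/2}\rho_j:\widetilde\CK\to\widetilde\CK'[b].
\]
It is a bounded above complex of coherent sheaves flat over $\bar S$, and is exact away from $U$.

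\vspace{3pt}\noindent\textbf{Step 2: The complex $\CC\otimes_{\bar S}\Bbbk$ has bounded cohomology.}
In very negative degrees it is the cone of the map $\sum\rho_j$ between the $2$-periodic complexes $\CK\otimes_S\Bbbk$ and $\CK'\otimes_S\Bbbk$, with differential $\iota_s+\sigma\wedge$. We show that this cone is exact at every closed point $x$. If $x$ is not fixed, then $\CK'$ vanishes near $x$, and $\sigma(x)\ne0$ makes the first complex contractible.

Let $x$ be fixed, and complete at $x$. The terms of the cone are flat over $Z^K\otimes_S\Bbbk$ via the coordinate projection $Z\to Z^K$. By the local criterion for exactness, it suffices to restrict to the closed fiber of this projection. That is the slice $\Spec\Bbbk[[N_x^\vee]]$. There $\CK'$ becomes $\bigwedge\CE_x^{\mathrm f}\otimes\ell_x$, with zero differential. Filter the restriction of $\CK$ by powers of the maximal ideal. The linear part of its differential is Clifford multiplication by $N_x$ on $\bigwedge\CE_x^{\mathrm m}\cong\bigwedge N_x$. So the associated graded complex is $\bigwedge\CE^{\mathrm f}_x$ tensored with the Koszul complex of the coordinates on $N_x$. Its cohomology is $\bigwedge\CE_x^{\mathrm f}\otimes\ell_x$, in filtration degree zero. By completeness, evaluation at $x$ identifies the cohomology of the restriction of $\CK$ with this subspace. The map $\sum\rho_j$ is the identity on it, as required.

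\vspace{3pt}\noindent\textbf{Step 3: Specialization.}
For $\zeta^{p^a}=1$ let $\CC_\zeta=\CC/(z-\zeta)$. Its terms are flat over $W$. By Step 2 and Nakayama's lemma it has bounded cohomology. So the class of its generic fiber specializes to
\[
[\CC\otimes_{\bar S}\Bbbk]\in G_0(U_\Bbbk)\cong G_0(P_\Bbbk),
\]
which does not depend on $\zeta$.

After inverting $p$, the complex $\CC$ is the direct sum of the $\CC_\zeta$. Hence the class of the generic fiber of $\CC_\zeta$ is the part of $(-1)^b[\CK']-[\CK]$ which lies over the points $y\in Y/X$ with $z(y)=\zeta$. Over $y$, the class $[\CK]$ is the restriction of the virtual structure sheaf of $U_y$. The obstruction theory has class $T^{\mathrm{vir}}+T_\varpi+\CO^{6}$, the last term coming from $R$. By \cite{Si} its virtual class is $\varpi^*[P_y]^{\mathrm{red}}$. Likewise $[\CK']$ comes from a virtual structure sheaf with virtual class $\varpi^*[P'_y]^{\mathrm{red}}$, twisted by $\ell$.

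Apply the homomorphism $G_0(P_\Bbbk)\to\BZ$ given by the generic rank of $R\delta_*$. Specialization commutes with $\varpi^*$, with proper pushforward and with the Riemann--Roch map. The Riemann--Roch class of a virtual structure sheaf is the virtual class plus terms of lower dimension. These terms do not contribute to the rank on the six-dimensional variety $J_\Bbbk$, and the twist by $\ell$ changes only them. We conclude that $\sum_{z(y)=\zeta}\Psi(y)$ is independent of $\zeta$. This implies \eqref{fourier}.
\qed

\section{The multiple cover formula}\label{recursion}
\subsection{Overview}
Let $u$ be a normal form, and let $p$ divide $rd_2$. Write $\rho,e_l,\nu$ for the $p$-adic valuations of $r,d_l,n$, and put $a=\rho+e_2$. We apply Theorem~\ref{local} with the following index $i$:
\[
\text{(I) }\ e_1<e_2,\ i=1;\qquad\text{(II) }\ e_1=e_2>0,\ i=3;\qquad\text{(III) }\ e_2=0<\rho,\ i=3 .
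\]
In each case $u'$ is integral. We show that $\sF$ satisfies the same relation as $\sD$.

\begin{prop}\label{Frel}
In all three cases,
\[
\int_{p^{a-1}Y}\psi\big(p^{1-a}y_i''\big)\Big(\sF(v_y)-\frac1p\,\sF(v_y')\Big)\,\mathrm dy=0 .
\]
\end{prop}

\subsection{Local coefficients}
The functions $\sm(v,k)$ and $\sn(v,k)$ are multiplicative in $k$. Their values $\sm_j(v),\sn_j(v)$ at $k=p^j$ depend only on the $p$-part of the datum; we set them to zero for $j<0$. From now on, orders and lattices are over $\BZ_p$. Let $O$ be the order of discriminant $-\Delta/p^{2j}$, let $\Fa=p^{-j}L(v)O$, and write $q=p^2$. If $O$ exists and contains $\Fa$, then
\[
\sm_j(v)=\sum q^{\deg z},\qquad0\le z\le[O/\Fa],\quad\deg z\le\min(j,\val h(v)),
\]
where $\deg z=\val N(z)$. We call $\val[O:\Fa]$ the colength. Comparing indices gives
\begin{equation}\label{colength}
\val[O:\Fa]\le\val g(v)-j .
\end{equation}
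If $O$ is not maximal, it is local with residue field $\BF_p$. There is then exactly one cycle $z$ of each degree up to the colength.

\begin{lemma}\label{full}
Let $v$ be positive and $j\le\val h(v)$. If $O$ is not maximal, then $\sm_j(v)=1+q+\dots+q^j$.
\end{lemma}

\begin{proof}
We may assume that $v$ is a normal form, so $j\le2\rho+e_1$. Then $O$ is generated by $\bar\tau_j=p^{2\rho-j}\bar\tau$, and $\Fa=p^\rho(\bar\tau_j,p^{2\rho+e_1+e_2-j})$. The colength is
\[
2\rho+\min(2\rho+e_1+e_2-j,\ 4\rho+e_1+e_2+e_3-2j)\ge2\rho+e_2\ge j.\qedhere
\]
\end{proof}

Let $Y_0\subset Y$ be defined by $r|y_l'$ and $r\gcd(d_m:m\neq l)\,|\,y_l''$ for all $l$. It contains $p^aY$. The operators $e^{c\vartheta_l}$ and $1+Q$, for $c\in\BZ_p$ and $Q\in\Hom(T',T)$, preserve the cohomology lattices of both $A$ and $A/K$. They act on $u+Y$ by translations which generate $Y_0$. So the data of $u+y$ and $(u+y)'$ depend only on $y$ modulo $Y_0$.

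\subsection{Proof of Proposition \ref{Frel}}\label{cases}
We will show
\begin{equation}\label{star}
\sum_{y\in p^{a-1}Y/p^aY}\psi\big(p^{1-a}y_i''\big)\big(\sm_j(u+y)-\sm_{j-1}((u+y)')\big)=
\begin{cases}-p^5&\text{in case (III) if }\rho=j=1,\\0&\text{otherwise.}\end{cases}
\end{equation}
This implies that the same sum with $\sn$ in place of $\sm$ always vanishes. Indeed, $\sn_j(w)=\sum_cp^{5c}\sm_{j-c}(w/p^c)$, and we apply \eqref{star} to $u/p^c$. In case (III) the term $c=\rho$ is not covered by \eqref{star}. There only $y=0$ contributes, and it gives $p^{5\rho}$ if $j=\rho$ and zero otherwise. This cancels the exceptional term from $c=\rho-1$. The proposition follows, because the factors prime to $p$ agree for all the classes involved.

For fixed $j$, all terms of \eqref{star} are computed in the same order $O$. The ideals are generated by $p^{-j}L(w)$ and $p^{-j}\cdot pL(w')$, where $w=u+y$. Put $b=\val h(u)=2\rho+e_1$.

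In cases (I) and (II) we may take all $y_l'=0$, so that $w=r(1,0,-\tilde\beta,-n)$. Let $e$ be the minimal valuation of the elementary divisors of $\tilde\beta$, and let $e'$ be that of their products in pairs. Then
\[
e=\min\big(e_l,\ \val(y_l''/r)\big),\qquad e'=\min\big(e_l+e_m,\ e_l+\val(y_l''/r)\big),
\]
where $l\neq m$ run over all indices. The same rule applies to $w'$, after dividing $y_i''$ and the $d_l$ with $l\ne i$ by $p$. Each class has its own pair $(e,e')$, and \eqref{uplus} gives
\begin{equation}\label{lattices}
\begin{aligned}
L(w)&=r^3\langle\bar\tau,\ p^{e'},\ p^e\tau,\ \tau^2\rangle,&\val h(w)&=2\rho+\min(\nu,e,e'),\\
pL(w')&=r^3\langle\bar\tau,\ p^{e'+1},\ p^e\tau,\ \tau^2/p\rangle,&\val h(w')&=2\rho+\min(\nu-1,e,e').
\end{aligned}
\end{equation}
The class $w'$ fails to be integral only if $\rho=0$ and $e=-1$. Then the last formula gives $-1$ and the sum over $z$ is empty, as it should be.

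\vspace{3pt}\noindent\textbf{Case (I).}
Only $y_1''$ matters modulo $Y_0$. Let $w_1$ and $w_2$ be the classes with $y_1''\equiv0$ and $y_1''\not\equiv0$ modulo $p^a$. With $c=e_1+e_2$, the pairs $(e,e')$ are
\[
w_1:(e_1,c),\quad w_2:(e_1,c-1),\quad w_1':(e_1,c-1),\quad w_2':(\min(e_1,e_2-2),c-2).
\]
We must show
\begin{equation}\label{relI}
\sm_j(w_1)-\sm_j(w_2)=\sm_{j-1}(w_1')-\sm_{j-1}(w_2').
\end{equation}
All four classes have $\val h=b$, except that $\val h(w_2')=b-1$ if $e_2=e_1+1$.

Let $j\le b$. Since $\tau/p^{e_1+1}$ is integral, $O$ is not maximal. Both sides vanish by Lemma~\ref{full}.

Let $j>b$. Then $\tau/p\in O$, and $\tau\equiv n$ modulo $\bar\tau$. So \eqref{lattices} shows that $w_1,w_1'$ both have the ideal $p^{3\rho-j}(\bar\tau,p^c)$, and $w_2,w_2'$ both have the ideal $p^{3\rho-j}(\bar\tau,p^{c-1})$. The bounds on $\deg z$ also agree, unless $e_2=e_1+1$. In that case $\val g(w_2)=2b$. The second ideal then has colength at most $b-1$ by \eqref{colength}, so the bound is irrelevant. This proves \eqref{relI}.

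\vspace{3pt}\noindent\textbf{Case (II).}
Write $c=e_1=e_2$. If $(y_1'',y_2'')\not\equiv0$ modulo $p^a$, then $w$ has the pair $(c-1,2c-1)$ for every $y_3''$, and these terms cancel. The pair of $w'$ does not depend on $y_1'',y_2''$. So let $y_1''=y_2''=0$, and let $w_1$ and $w_2$ be the classes with $y_3''\equiv0$ and $y_3''\not\equiv0$. The pairs are
\[
w_1:(c,2c),\quad w_2:(c-1,\,c+\min(c,e_3-1)),\quad w_1':(c-1,2c-2),\quad w_2':(c-2,2c-2),
\]
and the values of $\val h$ are $b,\,b-1,\,b-1,\,b-2$. We must show
\begin{equation}\label{relII}
\sm_j(w_1)-\sm_j(w_2)=q\,\big(\sm_{j-1}(w_1')-\sm_{j-1}(w_2')\big).
\end{equation}
The element $\alpha=\tau/p^c$ is integral, and its norm has valuation $e_3\ge c$. For $j<b$, both sides vanish by Lemma~\ref{full}. For $j\ge b$, the four ideals are $p^{\rho+b-j}$ times
\[
(\bar\alpha,p^c),\qquad(\bar\alpha,p^{\min(c,e_3-1)},p^{c-1}\alpha),\qquad(\bar\alpha,p^{c-1}),\qquad(\bar\alpha,p^{c-1},p^{c-2}\alpha).
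\]

Suppose $\nu=c$. Then $\BZ_p[\alpha]=\BZ_p\times\BZ_p$ is maximal, so only $j=b$ occurs. The ideals have multiplicity $\rho$ at one prime, and multiplicities $\rho+c$, $\rho+c-1$, $\rho+c-1$, $\rho+c-2$ at the other. Both sides of \eqref{relII} equal $q^{\rho+c}(1+q+\dots+q^\rho)$.

Suppose $\nu>c$. Then $\BZ_p[\alpha]$ is local with maximal ideal $(p,\alpha)$. For $j=b$ the colengths are at least $b,b-1,b-1,b-2$, and both sides equal $q^b$. For $j>b$ we have $\alpha/p\in O$. So the first two ideals agree, and the last two agree. By \eqref{colength} their colengths are at most $b-1$ and $b-2$. Both sides vanish.

\vspace{3pt}\noindent\textbf{Case (III).}
After rescaling the $p$-adic basis we have $d_1=d_2=1$ and $d_3=\tau\bar\tau$. This may replace $\psi$ by another non-trivial character. Let $\CR=\BZ_p[\tau]$, and define $\eta_l\in\CR$ by
\[
p^{\rho-1}\eta_l=y_l''-\bar\tau y_l'\quad(l=1,2),\qquad p^{\rho-1}\eta_3=\tau y_3''-y_3' .
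\]
The sum \eqref{star} runs over $\eta\in(\CR/p)^3$, and the character is $\psi$ of the $\tau$-coefficient of $\eta_3$.

Every $y$ is obtained from $u$ by applying a $\BQ_p$-linear combination of the operators $\vartheta_l$ and $Q$. Applying the same combination to \eqref{uplus} gives
\[
(u+y)^+=u^++p^{3\rho-1}\Big(\sum_{l=1,2}\eta_l(1+\tau\omega_l)\vartheta_l+\eta_3(\bar\tau+\omega_3)\vartheta_3\Big).
\]
Therefore
\begin{equation}\label{latticesIII}
L(w)=p^{3\rho-1}(p,\eta_1,\eta_2,\eta_3)\CR,\qquad pL(w')=p^{3\rho-2}(p\CR+\BZ_p\eta_3).
\end{equation}
The form $\theta_w-\theta_u$ factors through the projection to the isotropic summand $T'\oplus T^\vee$ of $\Lambda\otimes\BZ_p$, where it equals $2\chi(x_1u,x_2y)$. Passing to $A/K$ shrinks this summand and divides $\chi$ by $p$. Hence $\val h(w)\ge2\rho-1$ and $\val h(w')\ge2\rho-2$.

Let $j<2\rho$. By Lemma~\ref{full} the terms of \eqref{star} are independent of $y$ and cancel, provided that $w'$ is integral. This fails only if $\rho=1$ and $p\nmid y_3''$, which produces the term $-p^5$ for $j=1$.

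Let $j=2\rho+t$ with $t\ge0$. The ideals are $p^{\rho-1-t}(p,\eta_1,\eta_2,\eta_3)$ and $p^{\rho-2-t}(p,\eta_3)$. Their colengths do not exceed the bounds on $\deg z$, which we may therefore ignore. If $t>0$, then $\CR$ is local and its maximal ideal $\mathfrak p$ lies in $pO$. The ideals depend only on $\eta$ modulo $\mathfrak p$, while the character is non-trivial on $\mathfrak p$. So the sum vanishes.

If $t=0$, then $O=\CR$. Fix a cycle $z$. The $\eta$ for which $z$ is counted, if there are any, are those for which $\eta_1,\eta_2,\eta_3$ (respectively $\eta_3$) lie in a certain ideal containing $p$. The character is non-trivial on every such ideal except $p\CR$. So only $z=[\CR/p^\rho]$ contributes to the sum of the $\sm_j(w)$, and it gives $q^{2\rho}$. Only $z=[\CR/p^{\rho-1}]$ contributes to the sum of the $\sm_{j-1}(w')$, and it gives $p^4q^{2\rho-2}=q^{2\rho}$. This proves \eqref{star}.
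\qed

\subsection{Proof of Theorem \ref{main}}
By Proposition~\ref{nf} it suffices to treat positive classes, and for these $\sD(v)-\sF(v)$ depends only on the datum. We show that it vanishes, by induction on $(g(v),h(v))$ in the lexicographic order. Let $u$ be a normal form. If $rd_2=1$, then $\sF(u)=\sa(\Delta)$ and the claim is \eqref{base}.

Otherwise choose $p|rd_2$, deform to $E^3$, and subtract Proposition~\ref{Frel} from Theorem~\ref{local}(b). All integral classes which occur are positive. By \eqref{lattices} and \eqref{latticesIII} we have $pL(w')\supset L(u)$, so $g(v_y')<g(u)$. The same formulas show that $v_y$ is smaller than $u$, unless $y\in Y_0$. For $y\in Y_0$ the class $v_y$ has the datum of $u$, and the character equals $1$. So a positive multiple of $\sD(u)-\sF(u)$ is zero.
\qed

\subsection{Proof of Theorem \ref{curves}}
If at most one $d_i$ is positive, the claim is \eqref{OS}. Otherwise let $d_1|d_2|d_3$ with $d_2>0$. We use induction on $(d_1d_2,d_1)$, for all $n$ at once. The case $d_2=1$ is \eqref{base}.

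Let $p|d_2$. Theorem~\ref{local} applies with $r=1$ when $p|n$. Its proof uses the integrality of $\ch_3(u')$ only in the choice of $b$. If $p\nmid n$, the fixed locus is empty and $b$ is arbitrary, so the conclusion holds in that case too. Up to a twist, the classes $v_y$ and $v_y'$ are those of ideal sheaves with Euler characteristics $n$ and $n/p$. Their types are given by the pairs $(e,e')$ in cases (I) and (II), and do not depend on $n$. So the theorem gives
\[
\sD(w_1)-\sD(w_2)=p^{\mp1}\big(\sD(w_1')-\sD(w_2')\big),
\]
with the upper sign in case (I). Here $w_1=u$, and the other three classes are smaller or non-integral. By \eqref{rankone}, the identities \eqref{relI} and \eqref{relII} for $r=1$ and $n=0$ are identities between the numbers $\sn(d_1,d_2,d_3,k)$. Since $pk|n$ is equivalent to $k|(n/p)$, the right side of Theorem~\ref{curves} satisfies the same recursion for every $n$.
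\qed

\section{Negative discriminant}\label{walls}
\subsection{Overview}
For $\Delta<0$ we find a stability condition with no semistable objects of class $v$, and then cross walls.

\begin{lemma}\label{zero}
If $\Delta(v)<0$, there is a $\sigma\in\Stab^\circ(A)$ whose central charge vanishes on $v$.
\end{lemma}

\begin{proof}
After an autoequivalence, $v=e^Du$ has non-zero rank, with $u$ diagonal over $\BR$. Substituting $\sq=\pm\sqrt{-\Delta}$ in \eqref{uplus} writes $u$ as a difference of two real pure tensors $\prod_i(a_i+b_i\omega_i)$ with non-zero pairing. In (O1) take $B+\sqrt{-1}\,\omega=D+\sum z_i\omega_i$, where the $z_i$ lie in the upper half plane and $z_i=z_j$ whenever $d_i=d_j$. The central charge of $v$ vanishes if $\prod_if_i(z_i)$ equals a certain non-zero constant. Here the $f_i$ are real M\"obius transformations, with $f_i=f_j$ whenever $d_i=d_j$. Each $f_i(z_i)$ ranges over a half plane, so the product takes every non-zero value.
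\end{proof}

\subsection{Proof of Theorem \ref{negative}}
We first evaluate $\sF(v)$. We have $\sa(-1)=-1$, and $\sa(m)=0$ for $m<-1$. So only $k=\sqrt{-\Delta}$ contributes, and $\sn(v,k)=\sm(v,k)$. For this $k$ we have $O_k=\BZ\times\BZ$ and $v^+/k=(\gamma_1,-\gamma_2)$. Here $v=\gamma_1+\gamma_2$ is the unique decomposition into pure spinors, determined by the eigenspaces of $\mu_v$, and $|\chi(\gamma_1,\gamma_2)|=k$.

Thus $k$ is admissible if and only if the $\gamma_i$ are integral. By \cite{Mu} this means that they are semihomogeneous, as one sees after an autoequivalence which makes their ranks non-zero. In that case, order them so that $\chi(\gamma_1,\gamma_2)<0$, which gives \eqref{two}. Then $\Fa_k=r_1\BZ\times r_2\BZ$. Moreover $r_1r_2$ divides both $k$ and $h(v)$, since $\mu_v$ is bilinear in $\gamma_1$ and $\gamma_2$. This gives the stated value of $\sF(v)$.

If $v$ is not a sum of two semihomogeneous classes, then $\DT_\sigma(v)$ is constant by (O2) and vanishes by Lemma~\ref{zero}.

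Otherwise, $\Hom(E_1,E_2[1])$ and $\Hom(E_2,E_1[2])$ are non-zero. Since the $E_i$ are stable, $-1<\phi_2-\phi_1<2$ on all of $\Stab^\circ(A)$. So the central charges of $\gamma_1$ and $\gamma_2$ are aligned only where $\phi_1=\phi_2$. By (O2), $\DT_\sigma(v)$ is locally constant elsewhere. On passing from $\phi_2>\phi_1$ to $\phi_2<\phi_1$, Joyce's formula adds $(-1)^{k-1}k$ times the weighted Euler characteristic of $[M(\gamma_1)\times M(\gamma_2)/G]$. Half of this amount is added on the wall itself. The isogeny $G\to G/\Xi(E_1)\times G/\Xi(E_2)$ has degree $(k/r_1r_2)^2$. By (O3) the jump is therefore\footnote{In the arXiv version of \cite{OPT} the order of $\Xi(E_1)\cap\Xi(E_2)$ appears in the numerator. The orbifold Euler characteristic puts it in the denominator, and the resulting value agrees with \eqref{OS}. The results (O1)--(O3) do not depend on this factor.}
\[
(-1)^{k-1}k\,\Big(\frac{r_1r_2}k\Big)^2\sum_{a_1|r_1}\frac1{a_1^2}\sum_{a_2|r_2}\frac1{a_2^2}=(-1)^\Delta\,\sF(v).
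\]
Hence $\DT_\sigma(v)-\varepsilon(-1)^\Delta\sF(v)$ is constant on $\Stab^\circ(A)$. At the point given by Lemma~\ref{zero} we have $\DT_\sigma(v)=0$. There $\phi_2-\phi_1$ is an odd integer, so it equals $1$ and $\varepsilon=0$. The constant is zero.
\qed

\end{document}
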